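# Semidefinite Lifts of the Spanning Tree Polytope Have Nearly Cubic Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every semidefinite formulation of the spanning tree polytope of $K_n$ has at least $n^{3-o(1)}$ scalar variables. That is, if its blocks have orders $b_1,\dots,b_N$, then
$$\sum_i b_i^2\ge n^{3-o(1)}.$$
No symmetry is assumed, and the blocks may be arbitrarily large. The bound persists when arbitrary convex cones of bounded dimension are admitted, so it also covers second-order, exponential and power cones. Thus the cubic linear program of Martin and Wong has the optimal exponent among all these conic formulations. We also show that semidefinite formulations of quadratic total order need a block of order $n^{1-o(1)}$, and that blocks of order $b$ suffice for total order $O(n^3/\sqrt b)$.

## 1 Introduction

Let $P_{\mathrm{ST}}(K_n)$ be the convex hull of the incidence vectors of the spanning trees of $K_n$. By a theorem of Edmonds [7], it is cut out of its affine hull by nonnegativity and the subtour inequalities $x(E(S))\le |S|-1$. Martin [14] and Wong [21] showed that $O(n^3)$ inequalities suffice once auxiliary variables are allowed. Whether this is optimal was open for a long time. Pokutta [17] proved that it is for symmetric linear programs, and Pelleriti and Pokutta [16] then proved $\Omega(n^3/\log^7 n)$ for all linear programs.

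Semidefinite programs appear to escape this bound, since [17] also gives an exact SDP of matrix order $O(n^2)$. As noted there, however, that SDP has $O(n^4)$ scalar entries. Can any SDP, perhaps with many blocks of different sizes, have substantially fewer variables than the classical LP? We show that none can.

A *lift* of a polytope over a closed convex cone $\mathcal C$ represents it as an affine image of an affine section of $\mathcal C$. The dimension of $\mathcal C$ is the number of scalar variables of the conic program in standard form. Equations are free. For $\mathcal C=\mathbb R_+^N$ this is the usual size of an extended formulation.

**Theorem 1.1 (Main theorem).** *Fix $d\in\mathbb N$ and $\gamma>0$, and let $n$ be sufficiently large. Suppose $P_{\mathrm{ST}}(K_n)$ has a lift over $\mathcal C=\mathcal C_1\times\dots\times\mathcal C_N$, where each factor is a PSD cone of any order or a closed convex cone of dimension at most $d$. Then*
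$$\dim\mathcal C\ge n^{3-\gamma}.$$

In Martin's formulation, the slack of a set $S$ is a sum over tree edges, all oriented towards a common root in $S$. The size $n^3$ counts pairs of an edge and a root. Our proof finds edges and roots in an arbitrary lift, in three steps.

1. A block of order $b$ reacts to about $b$ vertices. For only about $b$ pairs $(u,w)$ can it concentrate on the event "$w\in S$, $u\notin S$". This assigns blocks to edges.
2. The zeros of a block on typical rows are controlled by about $b$ vertices, its *roots*. So the blocks of a typical edge together have about $\sum_i b_i^2/n^2$ roots, far fewer than $n$ if the theorem fails.
3. We take two random stars joined by a path, and a random row inside the left star. Moving the row to the right star on the roots of one path edge silences the blocks of that edge. This forces the blocks of the *last* path edge to lose a constant share of their mass. But their average mass is close to a bounded low-degree polynomial, which cannot react in this way to many nearly disjoint sets of roots.

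**Consequences for small cones.** The theorem also limits how far the SDP of [17] can be decomposed.

**Corollary 1.2.**

1. *Theorem 1.1 remains true if second-order cones of any dimension are admitted as factors.*
2. *For $3\le b\le n^2$, the least total order of an SDP lift with blocks of order at most $b$ lies between $n^{3-o(1)}/b$ and $O(n^3/\sqrt b)$. In particular, total order $n^{2+o(1)}$ requires a block of order $n^{1-o(1)}$.*

**What remains open.** We do not close the gap in Corollary 1.2(2). For linear programs alone, the bound of [16] is sharper than ours in the lower-order factor.

### Related work

**Spanning trees.** The closest results are [16, 17]. Double brooms, and the idea of comparing rows that differ in two adjacent vertices, come from [16]. Our proof does not use the results of that paper. Arguments based only on the support of the slack matrix stop at $O(n^2\log n)$ [12]. Grande and Sanyal [10] give the lower bound $\binom n2+1$ on the total order of an SDP lift. For general products of cones, this yields only a quadratic bound on the dimension.

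**Conic lifts.** Yannakakis [22] characterized linear lifts by factorizations, and Gouveia, Parrilo and Thomas [9] extended this to cones. Obstructions to lifts over products of small cones appear in [2, 8, 18]. Replacing factors by functions of few variables, or of low degree, goes back to [5, 13]. We need to do this with a loss only linear in the order of a block.

**Techniques.** Lemma 3.3 is a version for subspaces of the minimal-fragment argument of Park and Pham [15], which builds on [1]. The final step combines the Fourier calculation behind the pattern matrix method [19] with the use of Markov's inequality for block sensitivity by Nisan and Szegedy [23].

## 2 Preliminaries

### 2.1 The slack matrix and its blocks

Let $V=[n]$. For nonempty $S\subseteq V$ and a spanning tree $T$, the slack
$$M(S,T)=|S|-1-|T\cap E(S)|$$
is the number of components of $T[S]$ minus one. Put $M(\emptyset,T)=0$. We call the sets $S$ *rows*.

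Given a lift as in Theorem 1.1, replace $\mathcal C$ by its smallest face containing the affine section. This face is a product of faces, and faces of PSD cones are PSD cones. The section now meets the relative interior. Every subtour inequality is tight at some tree, so conic duality gives, as in [9],
$$M=\sum_iM_i,\qquad M_i(S,T)=\langle A_i(T),B_i(S)\rangle\ge0 .$$
We call the nonzero $M_i$ *blocks*. For a *PSD block*, $A_i(T)$ and $B_i(S)$ are PSD matrices of order $b_i$. The other blocks have rank at most $d$. We call them *small* and put $b_i=d$.

We have $\dim\mathcal C\ge\sum_i b_i^2/(2d^2)$, and $\gamma$ is arbitrary. It therefore suffices to fix $0<\gamma<1$ and derive a contradiction, for large $n$, from
$$\sum_i b_i^2\le n^{3-\gamma}.\tag{2.1}$$
We assume (2.1) until the end of Section 5.

We rescale the factors in the spirit of [4]. For a PSD block, restrict to the span of the ranges of the $A_i(T)$, and let $\bar A$ maximize the determinant over their convex hull. Optimality gives $\operatorname{tr}(\bar A^{-1}A_i(T))\le b_i$. After a congruence taking $\bar A$ to $I$,
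$$\operatorname{tr}A_i(T)\le b_i,\qquad \operatorname{tr}B_i(S)\le n .$$
For a small block, choose columns that form a basis of maximum volume. By Cramer's rule we may then take $A_i(T)\in[-1,1]^d$ and $B_i(S)\in[0,n]^d$.

Let $U_i(S),U_i'(T)\subseteq\mathbb R^{b_i}$ be the column spaces of $B_i(S)$ and $A_i(T)$. For both kinds of block,
$$M_i(S,T)=0\iff U_i(S)\perp U_i'(T).\tag{2.2}$$

### 2.2 Probabilistic and polynomial tools

Put
$$\varepsilon=\gamma/20,\qquad p=n^{-\varepsilon}.$$
We write $\mu_r(\Omega)$ for the law of a subset of $\Omega$ containing each element independently with probability $r$. Implicit constants may depend on all parameters that are fixed independently of $n$. "With high probability" (w.h.p.) means with probability $1-o(1)$. We write $x_+=\max(x,0)$ and $X+w=X\cup\{w\}$.

**Lemma 2.1 (Matrix concentration).** *Let $0\preceq Q_j\preceq RI$ have order $b$, let $\xi_j\in[-1,1]$ be independent with mean zero, and let $0<\eta\le1$. Except with probability $bn^{-20}$,*
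$$\sum_j(\xi_j-\eta)Q_j\preceq\frac{20R\ln n}{\eta}\,I .$$

*Proof.* For independent symmetric matrices $X_j$ and $\vartheta>0$, Tropp's bound [20, Theorem 3.6] states
$$\Pr\Big[\lambda_{\max}\Big(\sum X_j\Big)\ge x\Big]\le e^{-\vartheta x}\operatorname{tr}\exp\Big(\sum\log\mathbb E e^{\vartheta X_j}\Big).$$
Take $X_j=(\xi_j-\eta)Q_j$ and $\vartheta=\eta/R$. Hoeffding's lemma gives $\mathbb Ee^{\vartheta X_j}\preceq\exp(\vartheta^2Q_j^2/2-\vartheta\eta Q_j)\preceq I$. ∎

**Lemma 2.2 (Subsampling).** *Let $\frac14\le\alpha\le\frac12$, and let $f:2^\Omega\to[0,n^6]$ satisfy $\mathbb E_{\mu_p(\Omega)}f\le2n^{-\varepsilon}$. For large $n$, a set $\mathcal A\sim\mu_\alpha(\Omega)$ satisfies $\mathbb E_{\mu_{p/\alpha}(\mathcal A)}f\le n^{-\varepsilon/4}$ with probability at least $1-n^{-4}$.*

*Proof.* Write $\bar f(\mathcal A)$ for this expectation. Put $\zeta=\varepsilon/20$ and $\kappa=\lceil16/\varepsilon\rceil$. We claim that $\|\bar f\|_\kappa\le\|f\|_{1+\zeta}$ for all $f\ge0$.

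Such inequalities tensorize by Minkowski's inequality, so assume $|\Omega|=1$ and $\mathbb Ef=1$. Let $\delta=f(\Omega)-f(\emptyset)$, so that $|\delta|\le1/p$. The variable $\bar f-1$ has mean zero and absolute value at most $3p|\delta|\le3$. Hence $\mathbb E\bar f^\kappa\le1+O(p^2\delta^2)$.

On $[-1,1/p]$ we have $(1+y)^{1+\zeta}\ge1+(1+\zeta)y+\Omega(p^{1-\zeta}y^2)$. Since $f-1=(1-p)\delta$ with probability $p$, we get $\mathbb Ef^{1+\zeta}\ge1+\Omega(p^{2-\zeta}\delta^2)$. As $p\to0$, the claim follows.

Finally, $\|f\|_{1+\zeta}\le(2n^{6\zeta-\varepsilon})^{1/(1+\zeta)}\le n^{-\varepsilon/2}$. Apply Markov's inequality to $\bar f^\kappa$. ∎

The next lemma is a form of the sampling lemmas of Clarkson [6] and Karger [11].

**Lemma 2.3 (Random spans).** *Let $\varphi_y\in\mathbb R^b$ for $y\in\Omega$, let $X\sim\mu_\theta(\Omega)$, and let $m\in\mathbb N$. Suppose each $\varphi_y$ lies outside $\operatorname{span}\{\varphi_x:x\in X\}$ with probability at least $2^{-m}$. Then $|\Omega|\le2bm/\theta$.*

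*Proof.* We can couple $X$ so that it contains $m$ independent copies of $X'\sim\mu_{\theta/m}(\Omega)$. So each $\varphi_y$ is outside the span of $X'$ with probability at least $1/2$. Thus, with probability at least $\theta/(2m)$, we have $y\in X'$ and $\varphi_y$ is not spanned by the rest of $X'$. At most $b$ elements have this property at once. ∎

**Lemma 2.4 (Sensitivity).** *For all $d_0,s_0$ there is $C(d_0,s_0)$ with the following property. Let $P$ be a polynomial of degree at most $d_0$ with $|P|\le2$ on $[0,1]^F$. If each element of $F$ lies in at most $s_0$ of the sets $L_1,\dots,L_\ell\subseteq F$, then*
$$\sum_t|P(\mathbf 1_{L_t})-P(0)|\le C(d_0,s_0).$$

*Proof.* All norms on univariate polynomials of degree at most $d_0$ are equivalent. So there are $x_t\in[0,1/s_0]$ and $C_1=C_1(d_0,s_0)$ with
$$|P(\mathbf 1_{L_t})-P(0)|\le C_1|a_t|,\qquad a_t=P(x_t\mathbf 1_{L_t})-P(0).$$
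Let $I$ be the set of $t$ for which $a_t$ has a given sign, and let $\xi_t$ be independent Bernoulli variables with mean $\lambda$. Then $\mathbb EP(\sum_{t\in I}\xi_tx_t\mathbf 1_{L_t})$ is a polynomial in $\lambda$ of degree at most $d_0$, bounded by $2$ on $[0,1]$. Its derivative at $0$ is $\sum_{t\in I}a_t$. By Markov's inequality for polynomials, this has absolute value at most $4d_0^2$. ∎

## 3 What a single block can detect

Fix a block, drop its index, and write $g_T(S)$ for its entries. For a distribution $\nu$ on rows, put
$$\|g\|_\nu=\mathbb E_\nu g+n^{-5}.$$
We define normalized PSD matrices $B_\nu(S)$ as follows.

For a PSD block, let $B_\nu=\Sigma^{-1/2}B\Sigma^{-1/2}$ with $\Sigma=\mathbb E_\nu B+n^{-7}I$. Since $\langle A(T),\Sigma\rangle\le\|g_T\|_\nu$, all real coefficients $c_S$ satisfy
$$\sum_Sc_Sg_T(S)\le\|g_T\|_\nu\cdot\lambda_{\max}\Big(\sum_Sc_SB_\nu(S)\Big)_+ .\tag{3.1}$$

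For a small block, choose a maximum-volume basis among the functions $g_T/\|g_T\|_\nu$, and put it on the diagonal of $B_\nu$. Every $g_T/\|g_T\|_\nu$ is then a combination of the diagonal entries with coefficients in $[-1,1]$.

In both cases,
$$\mathbb E_\nu B_\nu\preceq I,\qquad\operatorname{tr}B_\nu(S)\le n^8 .$$

A *cube of rate $r$ on $D$* is the law of the union of a fixed set, disjoint from $D$, with a sample of $\mu_r(D)$. A *context* $\sigma$ of size $s$ prescribes the membership of $s$ vertices of $D$. We write $x_v=\mathbf 1[v\in S]$.

### 3.1 Vertices and pairs

**Lemma 3.1 (Influential vertices).** *Fix $s$ and $0<\eta\le 1$, and let $\nu$ be a cube of rate $r\le1/2$ on $D$. There is a set $\Gamma\subseteq D$ of size $O(b\,r^{-2s-4}\log n)$ such that*
$$\big|\mathbb E_\nu[g_T\mid\sigma,x_w=1]-\mathbb E_\nu[g_T\mid\sigma,x_w=0]\big|\le\eta\|g_T\|_\nu$$
*for every tree $T$, every $w\in D\setminus\Gamma$, and every context $\sigma$ of size at most $s$ avoiding $w$.*

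*Proof.* Let $\Gamma$ consist of the vertices $w$ for which the inequality can fail, and choose a violating context $\sigma_w$ for each. By (3.1), or by the choice of basis for a small block, there is a rank-one projector $Q_w$ such that the two conditional means of $\langle B_\nu,Q_w\rangle$ differ by more than $\eta/d$.

Put $\eta'=\eta r^{s+2}/(2d)$. With the appropriate sign in $\xi_w=\pm(x_w-r)$, we obtain
$$\mathbb E\langle B_\nu,\mathbf 1_{\sigma_w}\xi_wQ_w\rangle\ge2\eta' .$$

A digraph of outdegree at most $s$ is $(2s+1)$-colorable. So there is $W\subseteq\Gamma$ with $|W|\ge|\Gamma|/(2s+1)$ such that no $\sigma_w$ with $w\in W$ involves a vertex of $W$. Since $\mathbb EB_\nu\preceq I$, the matrix $Y=\sum_{w\in W}\mathbf 1_{\sigma_w}(\xi_w-\eta')Q_w$ satisfies
$$\mathbb E\langle B_\nu,Y\rangle\ge\eta'|W|.$$
Condition on the coordinates outside $W$ and apply Lemma 2.1. On its exceptional event we still have $\langle B_\nu,Y\rangle\le n^9$. Hence $\eta'|W|\le20b\ln n/\eta'+1$. ∎

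A PSD block can react to about $b^2$ pairs of vertices, through terms such as $(x_u-x_w)^2$. The next lemma shows that it can single out *one* of the four patterns for only about $b$ pairs. For distinct $u,w\in D$ and a context $\sigma$ avoiding them, let $g^{jk}=\mathbb E_\nu[g\mid\sigma,x_u=j,x_w=k]$ and
$$\Delta_{\sigma,u,w}\,g=g^{01}-136\,(g^{00}+g^{10}+g^{11}).$$

**Lemma 3.2 (Directed pairs).** *Fix $s$ and $0<\eta\le1$. Let $\nu$ be a cube of rate $1/2$ on $D$, and let $\nu'$ be any distribution on rows. Put*
$$e(u,w)=\max_{T,\ |\sigma|\le s}\frac{(\Delta_{\sigma,u,w}\,g_T-\eta\|g_T\|_\nu)_+}{\|g_T\|_{\nu'}}.$$
*Then*
$$\sum_{u\ne w}e(u,w)=O(\log^2n)\,\big(1+\mathbb E_\nu\operatorname{tr}B_{\nu'}\big).$$

*Proof.* *Small blocks.* Apply Lemma 3.1 with $s+1$. Then $e(u,w)=0$ unless both $u$ and $w$ lie in a set of size $O(\log n)$. Moreover, $e(u,w)\le2^{s+2}\mathbb E_\nu\operatorname{t\mathrm r}B_{\nu'}$ always holds.

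*PSD blocks.* By (3.1), for each pair there are a context $\sigma_{uw}$ and a matrix $0\preceq Q^0_{uw}\preceq I$ with $e(u,w)\le\Delta_{\sigma_{uw},u,w}\langle B_{\nu'},Q^0_{uw}\rangle$. Split $D$ into three classes. Keep the pairs with $u$ in the first class, $w$ in the second, and $\sigma_{uw}$ in the third. By a random choice, some splitting keeps a $3^{-s-2}$ fraction of $\sum e(u,w)$.

Condition on the coordinates in the third class. For the kept pairs put $Q_{uw}=Q^0_{uw}\mathbf 1_{\sigma_{uw}}/\Pr[\sigma_{uw}]$, which has norm at most $2^s$. Let
$$C_w=\sum_uQ_{uw},\qquad X_w=\sum_ux_uQ_{uw}.$$
The indicator of $(x_u,x_w)\ne(0,1)$ is at least $(x_u+1-x_w)/2$. So the kept sum is at most $4\,\mathbb E_\nu\langle B_{\nu'},Y\rangle$, where
$$Y=\sum_w\big(C_w-68X_w-68(1-x_w)C_w\big).$$

We bound $Y$ by two applications of Lemma 2.1, each with parameter $1/4$. First, except with probability $bn^{-19}$,
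$$C_w\preceq4X_w+\lambda I\quad\text{for all }w,\qquad\lambda=O(\log n).$$
Let $\Pi$ project onto the eigenvectors of $C_w$ with eigenvalue at least $2\lambda$. Put $E_w=C_w-\Pi C_w\Pi$, so that $0\preceq E_w\preceq C_w$ and $\|E_w\|\le2\lambda$. Using $0\preceq X_w\preceq C_w$,
$$\Pi C_w\Pi\preceq8\,\Pi X_w\Pi\preceq16X_w+16(I-\Pi)X_w(I-\Pi)\preceq16X_w+16E_w .$$
Thus $C_w\preceq16X_w+17E_w$.

The $E_w$ depend only on the third class. So, second, except with probability $bn^{-20}$,
$$\sum_wE_w\preceq4\sum_w(1-x_w)E_w+O(\log^2n)I .$$
Together these give $Y\preceq O(\log^2n)I$. On the exceptional events $\langle B_{\nu'},Y\rangle\le2^sn^{10}$, so they contribute $o(1)$. ∎

### 3.2 Kernels

We now turn to the zeros of a block. By (2.2), they are governed by spans of subspaces. Once a random set $H$ is available for free, each row can be replaced by a few of its subsets, its *kernels*.

**Lemma 3.3 (Kernels).** *Let $h=\lfloor\log_2n\rfloor$, let $H_0,\dots,H_h\sim\mu_{q'}(V)$ be independent, and put $H=\bigcup_rH_r$. There is a rule that assigns to these sets, and to any map $U$ from $2^V$ to subspaces of $\mathbb R^b$, a family $\mathcal K(U)$ of nonempty sets with the following properties.*

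1. *For every $S$, the space $U(S)$ lies in the sum of the spaces $U(S')$ with $S'\subseteq K\cup H$, where $K\subseteq S$ and $K\in\mathcal K(U)\cup\{\emptyset\}$.*
2. *If $U_1\subseteq U_2\subseteq\cdots$ is a fixed finite sequence of such maps, increasing pointwise, then the expected number of $m$-element sets in $\bigcup_j\mathcal K(U_j)$ is at most $b(4/q')^m$.*

*Proof.* Put $n_r=n2^{-r}$ and $U^0=U$. Given $U^r$ on sets of size at most $n_r$, define
$$W^r(Y)=\sum_{S\subseteq Y,\ |S|\le n_r}U^r(S),\qquad U^{r+1}(K)=W^r(K\cup H_r)\quad(|K|\le n_{r+1}).$$
Call $K\subseteq V\setminus H_r$ *$r$-new* if
$$W^r(K\cup H_r)\ne\sum_{y\in K}W^r\big((K\setminus\{y\})\cup H_r\big).$$
Let $\mathcal K(U)$ consist of the $r$-new sets with $n_{r+1}<|K|\le n_r$, for $0\le r\le h$.

*Property 1.* Let $|S|\le n_r$. By induction on $|S\setminus H_r|$, the space $W^r(S\cup H_r)\supseteq U^r(S)$ is the sum of $W^r(K\cup H_r)$ over the $r$-new sets $K\subseteq S$. For each such $K$, either $K\in\mathcal K(U)$, or the summand is $U^{r+1}(K)$ and we continue. After round $h$ only the empty set is left. Finally, $W^r(K\cup H_r)$ is a sum of spaces $U(S')$ with $S'\subseteq K\cup H$.

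*Property 2.* The size $m$ determines the round $r$, and $n_r<2m$. Condition on $H_0,\dots,H_{r-1}$ and fix $Y\subseteq V$. There are at most $b$ sets $S_1,S_2,\ldots\subseteq Y$ of size at most $n_r$ such that
$$W_j^r(Y)=\sum_kU_j^r(S_k)\quad\text{for every }j.$$
To find them, go through $j$ in increasing order and add a set whenever it enlarges the current sum. The dimension never decreases, so at most $b$ sets are added.

Suppose $K$ is $r$-new for some $U_j$ and $K\cup H_r=Y$. Then $K$ lies in some $S_k$, since otherwise each $S_k$ would miss an element of $K$. So $Y$ determines at most $b2^{n_r}\le b4^m$ candidates for $K$. As $\Pr[H_r=Y\setminus K]\le(q')^{-m}\Pr[H_r=Y]$, summing over $Y$ proves the claim. ∎

## 4 Building the random tree

We fix the constants
$$s_0=\lceil8/\gamma\rceil,\qquad d_0=\lceil10/\varepsilon\rceil,\qquad k=\lceil20/\varepsilon\rceil,$$
and an integer $\ell>1000\,(C(d_0,s_0)+1)$. Put $z=2\ell+4$ and $\eta_0=10^{-4}$, and let $\eta>0$ be sufficiently small in terms of $z$. We also use the probabilities
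$$q=\frac1{4\ell},\qquad q'=\frac q{h+1},\qquad\theta=\frac p{p+2q}.$$

### 4.1 A ground set without popular roots

A *reservoir* $\omega=(R,H_0,\dots,H_h)$ consists of independent sets $R\sim\mu_q(V)$ and $H_r\sim\mu_{q'}(V)$.

Fix $R$, a block $i$, and $G'\subseteq V$. Call $\varphi\in\mathbb R^{b_i}$ *negligible at $(S,G')$* if
$$\Pr_{X\sim\mu_\theta(R\cap G')}\big[\varphi\not\perp U_i(S\cup X)\big]\le n^{-20}.$$
Let $\widetilde U_{i,G'}(S)$ be the orthogonal complement of the negligible vectors. A union bound over a maximal linearly independent set of them gives
$$\Pr_X\big[U_i(S\cup X)\not\subseteq\widetilde U_{i,G'}(S)\big]\le b_in^{-20}.\tag{4.1}$$

We define deterministic sets $V=G_1\supsetneq G_2\supsetneq\cdots$ in stages. At stage $j$, put
$$\widehat U_{i,j}=\sum_{j'\le j}\widetilde U_{i,G_{j'}}.$$
Let $L_{i,j}(\omega)$ be the union of the sets of size at most $k$ in $\mathcal K(\widehat U_{i,j})$. Its elements are the *roots* of block $i$. Call $y\in G_j$ *popular* if
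$$\sum_ib_i\Pr_\omega[y\in L_{i,j}(\omega)]>n^{2-\gamma/2}.$$
Delete the popular vertices to obtain $G_{j+1}$, and stop when there are none.

By Lemma 3.3(2), applied conditionally on $R$, we have $\mathbb E|\bigcup_jL_{i,j}|=O(b_i\log^kn)$. By (2.1), only $O(n^{1-\gamma/2}\log^kn)$ vertices are therefore deleted over all stages. Write $G,\widehat U_i,L_i$ for the objects of the last stage. Then
$$|G|\ge n/2,\qquad\sum_ib_i\Pr_\omega[y\in L_i(\omega)]\le n^{2-\gamma/2}\quad(y\in G).\tag{4.2}$$

Next we assign blocks to directed edges. Put $\nu_G=\mu_{p/2}(G)$. For distinct $u,w\in G$ and $D_0\subseteq G\setminus\{u,w\}$, let $f_i(D_0,u,w)\in[0,n^6]$ be the quantity $e(u,w)$ of Lemma 3.2 for block $i$, with
$$s=0,\qquad\nu=\mu_{1/2}(D_0+u+w),\qquad\nu'=\nu_G .$$
The *blocks of $(u,w)$* are
$$J(u,w)=\big\{i:\ \mathbb E_{D_0\sim\mu_p(G\setminus\{u,w\})}f_i(D_0,u,w)\ge n^{-\varepsilon}\big\}.$$
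Averaging Lemma 3.2 over $D\sim\mu_p(G)$ gives $p^2\sum_{u,w}\mathbb Ef_i=O(b_i\log^2n)$. Hence
$$|\{(u,w):i\in J(u,w)\}|=O(b_in^{3\varepsilon}\log^2n).\tag{4.3}$$

### 4.2 The tree and its rows

Choose a uniformly random sequence of $z$ distinct vertices of $G$, the *spine*
$$Z=(a,\ u_1,w_1,\ \dots,\ u_\ell,w_\ell,\ u_*,w_*,\ c).$$
We call $a$ and $c$ the *centers*. For $t\in[\ell]\cup\{*\}$, let $P_t$ be the set of spine vertices before $u_t$, let $Y_t$ be the set of those after $w_t$, and put $J_t=J(u_t,w_t)$.

Given $Z$, choose independent reservoirs $\omega_t=(R_t,H_{t,0},\dots,H_{t,h})$ for $t\in[\ell]$, conditioned on
$$R_t\cap Z=Y_t,\qquad H_{t,r}\cap Z=\emptyset\quad\text{for all }r.\tag{4.4}$$
This event has probability bounded below by a positive constant.

Let $F$ be the set of vertices of $G\setminus Z$ that lie in none of the reservoir sets. Given $Z$, it has law $\mu_{2\alpha}(G\setminus Z)$ for some $\alpha\in[\frac14,\frac12]$.

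Choose $\chi\in\{\pm1\}^F$ uniformly. The tree $T$ consists of the spine path with all other vertices as leaves. The vertices $y\in F$ with $\chi_y=1$ are attached to $a$, and the remaining leaves are attached to $c$.

Define $\Lambda_0=\emptyset$ and
$$\Lambda_t=F\cap\bigcup_{i\in J_t}L_i(\omega_t)\qquad(t\in[\ell]).$$
In *experiment $t\in\{0,\dots,\ell\}$*, the allowed leaves are
$$\mathcal A=\{y\in F\setminus\Lambda_t:\chi_y=1\}\cup\{y\in\Lambda_t:\chi_y=-1\}.$$
We sample $D_0\sim\mu_{p/\alpha}(\mathcal A)$ and then $S_0\sim\mu_{1/2}(D_0)$. For $X\subseteq Z$, the *mass* of block $i$ is
$$m_i(X)=\mathbb E\big[M_i(S_0\cup X,T)\mid T,D_0\big].$$

The point of the construction is that the rows alone do not reveal the experiment. Given $Z$ and the reservoirs, $\mathcal A$ is a uniform subset of $F$. So in every experiment, given $Z$,
$$\mathcal A\sim\mu_\alpha(G\setminus Z),\qquad D_0\sim\mu_p(G\setminus Z).\tag{4.5}$$

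**Lemma 4.1 (Small overlap).** *W.h.p. each vertex lies in at most $s_0$ of the sets $\Lambda_t$.*

*Proof.* Fix $y\in G$. Given $Z$, the events $y\in\bigcup_{i\in J_t}L_i(\omega_t)$ are independent. Each has probability $O(\sum_{i\in J_t}\Pr_\omega[y\in L_i(\omega)])$, a bound that depends only on $(u_t,w_t)$. By (4.2) and (4.3), its mean is $O(n^{3\varepsilon-\gamma/2}\log^2n)\le n^{-\gamma/4}$.

The joint law of the $\ell$ pairs has density at most $2$ with respect to independent pairs. So any $s_0$ of the events occur together with probability at most $2n^{-2}$. Take a union bound. ∎

### 4.3 Localizing mass at an edge

**Lemma 4.2 (Localization).** *Consider any experiment and any spine pair $(u,w)=(u_{t'},w_{t'})$ with $t'\in[\ell]\cup\{*\}$. Put $J=J(u,w)$ and*
$$\Delta_i(X)=m_i(X+w)-136\big(m_i(X)+m_i(X+u)+m_i(X+u+w)\big).$$
*W.h.p. the following hold.*

*(a) For every $X\subseteq Z$,*
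$$\sum_{i\in J}\big|m_i(X)-m_i(X\cap\{u,w\})\big|\le\eta_0 .$$

*(b) Let $a\in X\subseteq Z\setminus\{u,w\}$. If $c\in X$, or if we are in experiment $0$, then*
$$\sum_{i\notin J}\Delta_i(X)_+\le\eta_0 .$$

*Proof.* Write $g_i=M_i(\cdot,T)$, $D=D_0\cup Z$ and $\nu=\mu_{1/2}(D)$. By (4.5), given $D$, the spine is a uniform sequence of distinct elements of $D$. Also $|D|\ge pn/4$ w.h.p.

*No block sees a pair and a third vertex.* Let $\Gamma_i^0$ be the set from Lemma 3.1 for $\nu_G$, with $s=1$ and accuracy $1/4$. Let $\Gamma_i$ be its union with the set for $\nu$, with $s=z$ and accuracy $\eta$. Then $\Gamma_i$ depends only on $D$, and $|\Gamma_i|=O(b_in^{6\varepsilon}\log n)$.

Let $\nu_a$ and $\nu_{ac}$ be the cubes of rate $1/2$ on $D\setminus\{a,c\}$ with fixed sets $\{a\}$ and $\{a,c\}$. Apply Lemma 3.2 to each of them, with $s=z$ and with $\nu'$ the cube itself. Let $\mathcal E_i$ consist of the pairs with $e>\eta$ in either application, together with the pairs counted in (4.3). Then $\mathcal E_i$ depends only on $(D,a,c)$, and $|\mathcal E_i|=O(b_in^{3\varepsilon}\log^2n)$.

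Reveal the centers, then $(u,w)$, then the rest of the spine. The probability that some block has $(u,w)\in\mathcal E_i$ and a vertex of $Z\setminus\{u,w\}$ in $\Gamma_i$ is
$$O\Big(\sum_i\frac{b_i^2n^{9\varepsilon}\log^3n}{(pn)^3}\Big)=O(n^{12\varepsilon-\gamma}\log^3n)=o(1).$$
Assume this does not happen, and put $\mathcal I=\{i:(u,w)\in\mathcal E_i\}\supseteq J$.

*Total norms.* A row containing both centers has slack at most $z$. For $i\in\mathcal I$, conditioning $\nu$ on both centers being present changes the mean of $g_i$ by at most $\frac12\|g_i\|_\nu$. The same holds for $\nu_G$ and $i\in\mathcal I^0=\{i:a,c\notin\Gamma_i^0\}$, and $\mathcal I^0\supseteq\mathcal I$. Therefore
$$\sum_{i\in\mathcal I}\|g_i\|_\nu\le2(z+1),\qquad\sum_{i\in\mathcal I^0}\|g_i\|_{\nu_G}\le2(z+1).\tag{4.6}$$

*Part (a).* For $i\in\mathcal I$, deleting the other spine vertices one at a time gives
$$\big|m_i(X)-m_i(X\cap\{u,w\})\big|\le z\eta\|g_i\|_\nu .\tag{4.7}$$
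Together with (4.6), this proves (a).

*Part (b).* Let $\nu_X$ be $\nu_{ac}$ if $c\in X$, and $\nu_a$ otherwise. In the second case we are in experiment $0$, so $D_0$ consists of leaves of $a$. In both cases all rows of $\nu_X$ have slack at most $z$. For $i\notin\mathcal I$ we have $\Delta_i(X)\le2\eta\|g_i\|_{\nu_X}$. These blocks thus contribute at most $2\eta(z+1)$.

For $i\in\mathcal I\setminus J$, note that $\|g_i\|_{\mu_{1/2}(D_0+u+w)}\le2^z\|g_i\|_\nu$. By (4.7) and the definition of $f_i$,
$$\Delta_i(X)\le f_i(D_0,u,w)\,\|g_i\|_{\nu_G}+(409z+2^z)\,\eta\,\|g_i\|_\nu .$$
By (4.6), the second terms sum to at most $\eta_0/3$ for small $\eta$.

For the first terms, let $i\notin J$. A sample of $\mu_p$ avoids $Z$ with probability at least $1/2$, so $f_i$ has mean at most $2n^{-\varepsilon}$ under $\mu_p(G\setminus Z)$. There are at most $n^3$ blocks. By (4.5) and Lemma 2.2, w.h.p. all $i\notin J$ satisfy $\mathbb E[f_i\mid Z,T,\mathcal A]\le n^{-\varepsilon/4}$.

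Neither $\mathcal I^0$ nor $\|g_i\|_{\nu_G}$ depends on $D_0$. So (4.6) and Markov's inequality give $\sum_{i\in\mathcal I^0\setminus J}f_i\|g_i\|_{\nu_G}\le\eta_0/3$ w.h.p. ∎

### 4.4 Silencing an edge

**Lemma 4.3 (Silencing).** *In experiment $t\in[\ell]$, w.h.p.*
$$\sum_{i\in J_t}m_i(\{w_t\})\le\eta_0 .$$

*Proof.* Let $Q$ be the vertex set of the component of $T-u_tw_t$ that contains $w_t$. It contains $R_t$ and all $H_{t,r}$. Every row $S$ with $Y_t\subseteq S\subseteq Q$ is connected in $T$, so it has slack zero.

*Step 1: w.h.p.,*
$$U_i'(T)\perp\widehat U_i(S)\quad\text{for all }i\in J_t\text{ and all }S\subseteq Q.\tag{4.8}$$
Condition on $Q$, on $R_t$, and on the spine up to $w_t$. The remaining spine vertices $y_1,\dots,y_m$ then form a uniform sequence of distinct elements of $R_t\cap G$, since all such sequences give outcomes of equal probability. W.h.p. $|R_t\cap G|\ge qn/4$.

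Fix $i$ and put $\delta_j=n^{-20}(2n)^{-j}$. Say that $\varphi$ is *$j$-null* if, for every $S\subseteq Q$ and every stage set $G'\in\{G_1,G_2,\dots\}$,
$$\Pr_{X\sim\mu_\theta(R_t\cap G')}\big[\varphi\not\perp U_i(S\cup X\cup\{y_1,\dots,y_j\})\big]\le\delta_j .$$
By (2.2), every vector of $U_i'(T)$ is $m$-null. Every $0$-null vector is orthogonal to $\widehat U_i(S)$ for all $S\subseteq Q$.

Given $y_1,\dots,y_j$, call $y\in R_t\cap G$ *critical* if some vector $\varphi_y$ is not $j$-null but is $(j+1)$-null for the choice $y_{j+1}=y$. Let $y$ be critical, take $S,G'$ witnessing that $\varphi_y$ is not $j$-null, and write $W=U_i(S\cup X\cup\{y_1,\dots,y_j\})$.

We have $\varphi_y\not\perp W$ with probability more than $\delta_j$. For each critical $y'$, the probability that $y'\in X$ and $\varphi_{y'}\not\perp W$ is at most $\delta_{j+1}$. So, with probability at least $\delta_j-n\delta_{j+1}=\delta_j/2$,
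$$\varphi_y\notin\operatorname{span}\{\varphi_{y'}:y'\in X\text{ critical}\}.$$
Since $G\subseteq G'$, the critical vertices enter $X$ independently with probability $\theta\ge p$. By Lemma 2.3 there are $O(b_in^\varepsilon\log n)$ of them.

Thus (4.8) fails for block $i$ with conditional probability $O(b_in^{\varepsilon-1}\log n)$. By (4.3) and (2.1), the total failure probability is $O(n^{4\varepsilon-\gamma}\log^3n)+o(1)=o(1)$.

*Step 2: the row $S=S_0+w_t$ is typical.* We claim that, except with probability $O(n^{-6})$, every block $i$ satisfies:

1. $S$ contains no set of size greater than $k$ from $\mathcal K(\widehat U_i)$, formed with $\omega_t$;
2. $U_i(S)\subseteq\sum_{S''\subseteq S}\widehat U_i(S'')$.

Given $Z$ and the reservoirs, vertices enter $S_0$ independently with probability at most $p$. By Lemma 3.3(2) and (4.4), the first property fails for $i$ with probability
$$O\Big(\sum_{j>k}b_i(4/q')^jp^{j-1}\Big)=O(b_in^{-10}).$$

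For the second, consider an unconditioned model. Independently, each vertex of $G$ lies in $S$ with probability $p/2$, in $R$ with probability $q$, and never in both. Vertices outside $G$ lie in $R$ with probability $q$. Given $Z$, the actual law of $(S,R_t)$ is this model conditioned on $S\cap Z=\{w_t\}$ and $R\cap Z=Y_t$, an event of probability $\Omega(p)$.

In the model, given $E=S\cup(R\cap G)$, the set $S$ has law $\mu_\theta(E)$. Draw $n^{10}$ further independent sets $S_j\sim\mu_\theta(E)$. Among any family of subspaces of $\mathbb R^{b_i}$, at most $b_i$ are not contained in the sum of the others. By exchangeability,
$$U_i(S)\subseteq\sum_jU_i(S_j)$$
except with probability $b_in^{-10}$.

Given $S$, $R$ and $S_j\cap S$, the rest of $S_j$ has law $\mu_\theta(R\cap G)$. By (4.1), except with probability $b_in^{-10}$, we have $U_i(S_j)\subseteq\widehat U_i(S_j\cap S)$ for all $j$. Conditioning costs a factor $O(1/p)$, and $\sum_ib_i\le n^3$. This proves the claim.

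*Step 3: conclusion.* Assume (4.8) and both properties, and let $i\in J_t$. By Lemma 3.3(1), $U_i(S)$ lies in a sum of spaces $\widehat U_i(S')$ with
$$S'\subseteq(S\cap L_i(\omega_t))\cup\bigcup_rH_{t,r}.$$
In experiment $t$, every vertex of $S_0\cap L_i(\omega_t)$ is a leaf of $c$. So $S'\subseteq Q$, and (4.8) and (2.2) give $M_i(S,T)=0$.

The exceptional rows of Step 2 have slack at most $n$, so their expected contribution is $O(n^{-5})$. Markov's inequality finishes the proof. ∎

## 5 Proof of Theorem 1.1

We track the mass of the blocks of the last spine pair,
$$m_*=\sum_{i\in J_*}m_i(\{a,w_*,c\}).$$
The rows involved have slack exactly $1$, so $0\le m_*\le1$. By Lemma 4.2(a), in every experiment w.h.p.
$$\Big|\sum_{i\in J_*}m_i(X)-m_*\Big|\le2\eta_0\quad\text{whenever }w_*\in X,\ u_*\notin X.\tag{5.1}$$

*Experiment $0$.* All allowed leaves are attached to $a$. So the patterns $P_*$, $P_*+u_*$ and $P_*+u_*+w_*$ have slack $0$, while $P_*+w_*$ has slack $1$. By Lemma 4.2(b), the blocks outside $J_*$ have mass at most $\eta_0$ on $P_*+w_*$. Hence w.h.p.
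$$m_*\ge1-3\eta_0 .\tag{5.2}$$

*Experiment $t\in[\ell]$.* Let $X=P_t+w_*+c$. The patterns $X$, $X+u_t$ and $X+u_t+w_t$ have slack $1$. The pattern $X+w_t$ has slack $2$, because $w_t$ is isolated.

By (5.1), the blocks outside $J_*$ have mass at most $1-m_*+2\eta_0$ on each of the first three patterns, and at least $1-2\eta_0$ on $X+w_t$. By Lemmas 4.2(a) and 4.3, the blocks in $J_t$ have mass at most $2\eta_0$ on $X+w_t$. Applying Lemma 4.2(b) to the blocks outside $J_t\cup J_*$ gives
$$1-2\eta_0\le2\eta_0+408\,(1-m_*+2\eta_0)+\eta_0 .$$
Hence w.h.p.
$$m_*\le1-\tfrac1{500}.\tag{5.3}$$

*The average mass has low degree.* Fix $Z$ and the reservoirs. For $L\subseteq F$, let $\psi(L)\in[0,1]$ be the mean of $m_*$ over $\chi$ and $D_0$ when $L$ is used in place of $\Lambda_t$.

Concatenate the factors of the blocks in $J_*$ to write
$$\sum_{i\in J_*}M_i(S_0\cup\{a,w_*,c\},T)=\langle\mathbf a(\chi),\mathbf b(S_0)\rangle .$$
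By the rescaling in Section 2.1, the Euclidean norms satisfy $\|\mathbf a\|\le n^{3/2}$ and $\|\mathbf b\|\le n^{5/2}$.

Each $y\in F$ lies in $S_0$ with probability $r=p/(4\alpha)\le p$. The pairs $(\chi_y,x_y)$ are independent across $y$. Their correlation is $\rho=\sqrt{r/(1-r)}\le\sqrt{2p}$ for $y\notin L$, and $-\rho$ for $y\in L$. Expanding $\mathbf a$ and $\mathbf b$ in the orthonormal Fourier bases of their product measures, which do not depend on $L$, gives
$$\psi(L)=\sum_{I\subseteq F}\rho^{|I|}(-1)^{|I\cap L|}\,\langle\hat{\mathbf a}(I),\hat{\mathbf b}(I)\rangle .$$
By Cauchy–Schwarz and Parseval, the terms with $|I|>d_0$ contribute at most $\rho^{d_0}n^4=O(1/n)$.

So $\psi(L)=P(\mathbf 1_L)+O(1/n)$ for a multilinear polynomial $P$ of degree at most $d_0$. By multilinearity, $|P|\le2$ on $[0,1]^F$. Lemmas 2.4 and 4.1 now give, averaging over $Z$ and the reservoirs,
$$\sum_{t=1}^\ell\mathbb E\big[\psi(\emptyset)-\psi(\Lambda_t)\big]\le C(d_0,s_0)+o(1).$$
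By (5.2) and (5.3), every summand is at least $1/1000$ for large $n$. This contradicts the choice of $\ell$. Hence (2.1) is false, which proves the theorem. ∎

## 6 Formulations with blocks of prescribed order

We finish by cutting the Gram matrix construction of [17] into pieces.

**Proposition 6.1.** *For $3\le b\le n^2$, the polytope $P_{\mathrm{ST}}(K_n)$ has an SDP lift with blocks of order at most $b$ and total order $O(n^3/\sqrt b)$.*

*Proof.* Put $g=\lfloor\sqrt{b/3}\rfloor$ and split $V$ into $\lceil n/g\rceil$ classes of size at most $g$. We use one block for each unordered pair of classes $V_1,V_2$, possibly equal, and each class $V_3$. Let $E'$ be the set of edges between $V_1$ and $V_2$. The block is indexed by $E'$ and by the pairs $(r,v)\in V_3\times(V_1\cup V_2)$, so its order is at most $3g^2\le b$.

Let $(f_e)$ be an orthonormal basis indexed by the edges. The factor of a tree $T$ is the Gram matrix of the following vectors:

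- for $e\in E'$, the vector $\mathbf 1[e\in T]f_e$;
- for $(r,v)$, the vector $f_e$ if the path in $T$ from $v$ to $r$ starts with an edge $e\in E'$, and $0$ otherwise.

For a nonempty row $S$, let $r=\min S$. Its factor is $0$ if $r\notin V_3$. Otherwise it is $yy^{\mathsf T}$, where $y$ equals $1$ on the pairs $(r,v)$ with $v\in S$, equals $-1$ on the edges inside $S$, and vanishes elsewhere.

The inner product of the two factors counts the tree edges in $E'$ that leave $S$ in the direction of $r$. Every component of $T[S]$ other than that of $r$ has exactly one such edge, so the sum over all blocks is $M(S,T)$. The nonnegativity constraints need $\binom n2$ further blocks of order one. By [9], this factorization yields a lift, of total order $O((n/g)^3g^2+n^2)=O(n^3/\sqrt b)$. ∎

*Proof of Corollary 1.2.* A second-order cone of dimension $m$ has a lift over $O(m)$ cones of dimension three [3], which gives the first statement. The second follows from Proposition 6.1, Theorem 1.1 and $\sum_ib_i^2\le b\sum_ib_i$. ∎

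## AI use statement

This paper was written by an AI system. Its proofs have not been machine-checked.
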